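\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\En}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\cc}{\mathsf c}
\newcommand{\sn}{\mathsf s}
\newcommand{\Gk}{\mathsf G}
\newcommand{\Pk}{\mathsf P}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\osc}{osc}

\title{Logarithmic corrections to the spectral dimension\\ of causal triangulations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the exact rate at which causal triangulations are recurrent. For the uniform infinite causal triangulation, and for the triangulation associated with any generic random tree, the resistance between the root and height $r$ is almost surely asymptotic to a deterministic constant times $(\log r)^2$. The best earlier bounds were of order $\log r$ from below and $\exp(C\sqrt{\log r})$ from above. The generating function for return probabilities almost surely diverges like the square of a logarithm. We also show that, in probability, the return probability at time $2t$ is of order $(\log t)/t$ and the displacement of the walk is of order $\sqrt{t/\log t}$.
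\end{abstract}

\section{Introduction}

Random walk is a standard probe of the geometries that occur in discrete models of quantum gravity. In the two-dimensional causal model of Ambj\o rn and Loll \cite{AL}, space-time is a planar triangulation $G$ in which the vertices at distance $k$ from a root $o$ form a cycle $S_k$. Let $p_G(t)$ be the probability that simple random walk started at $o$ is at $o$ after $t$ steps. The spectral dimension is $d_s$ if $p_G(2t)=t^{-d_s/2+o(1)}$. When $d_s=2$, the finer behaviour of the walk is described by
\[
Q_G(x)=\sum_{t\ge0}(1-x)^{t/2}p_G(t)
\]
as $x\to0$, and by the effective resistance $R_G(r)$ between $o$ and $S_r$ as $r\to\infty$.

Durhuus, Jonsson and Wheater \cite{DJW} constructed the uniform infinite causal triangulation and proved that it is almost surely recurrent. They bounded $R_G(r)$ from below by the resistance of a reduced model in which each $S_k$ is collapsed to a point. That resistance has mean of order $\log r$, and they showed that the mean of $Q$ in the reduced model is $O(|\log x|)$. Reduced models have since been used in place of the triangulation in studies of diffusion \cite{GWZ}. Curien, Hutchcroft and Nachmias \cite{CHN} proved the conjecture of \cite{DJW} that $d_s=2$. For causal maps and triangulations built from critical trees of finite variance, they showed that $R_G(r)\le e^{C\sqrt{\log r}}$ and that the walk travels a distance $t^{1/2+o(1)}$. To our knowledge these bounds have not been improved; see \cite{review} for a survey.

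We show that neither resistance bound is sharp. For each generic ensemble, including the uniform one, there is a constant $\sigma_*\in[\sqrt3,\infty)$ such that almost surely
\[
R_G(r)\sim\frac{(\log r)^2}{2\pi\sigma_*},\qquad
Q_G(x)\sim\deg(o)\,\frac{(\log x)^2}{8\pi\sigma_*}.
\]
Here $\sim$ means that the ratio tends to $1$. These are Theorems \ref{thm:R} and \ref{thm:Q}. Theorem \ref{thm:p} states that, in probability, $p_G(2t)$ is of order $(\log t)/t$ and the distance travelled is of order $\sqrt{t/\log t}$.

Informally, the reason is that the fluctuations in the length of space make the medium more anisotropic at every scale. At scale $r$ the conductivity is proportional to $\log r$ in the space direction and to $1/\log r$ in the time direction, while the product of the two converges to $\sigma_*^2$.

Several of our tools have precedents. A different block renormalization, for graph distances, is the basis of \cite{CHN}. Homogenizing scale by scale with a running coefficient is the strategy of \cite{CMOW,ABK} for diffusion in a critical random drift. Energies with affine boundary values were used in stochastic homogenization by Dal Maso and Modica \cite{DM}, and the blow-up argument in Section \ref{sec:cond} follows the method of Fonseca and M\"uller \cite{FM}. The conservation of the product of the conductivities reflects planar duality \cite{Keller}.

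Section \ref{sec:ens} defines the ensembles and their decomposition into blocks. In Section \ref{sec:ren} we bound the energy of a block from above by induction on the scale, and in Section \ref{sec:cond} we show that the best such bound is attained. The resistance is computed in Section \ref{sec:res} and the walk is treated in Section \ref{sec:walk}. We close with some open questions.

\section{Ensembles of causal triangulations}\label{sec:ens}

Fix a critical Galton--Watson (GW) process which is \emph{generic}. This means that its offspring generating function $f$ is analytic in a neighbourhood of the closed unit disk and that $\gamma=f''(1)>0$. Positive constants $c,C$ may depend on $f$ and may change from line to line. We write $a\asymp b$ for $cb\le a\le Cb$, and $\|\cdot\|_\alpha$ for the $L^\alpha$ norm of a random variable.

\subsection{Blocks and the infinite triangulation}

Run the process for $T$ generations from $n$ ordered individuals, and let $Z_0=n,Z_1,\dots,Z_T$ be the generation sizes. Let $C_t(i)$ be the number of children of the first $i$ individuals of generation $t$. The \emph{block} $B(n,T)$, of \emph{width} $n$ and \emph{height} $T$, is the graph with vertices $(i,t)$, where $0\le t\le T$ and $0\le i\le Z_t$, and the following edges:
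\begin{itemize}
\item for $i<Z_t$, from $(i,t)$ to $(i+1,t)$;
\item for $i<Z_t$ and $t<T$, from $(i,t)$ to each $(j,t+1)$ with $C_t(i)\le j\le C_t(i+1)$;
\item for $t<T$, from $(Z_t,t)$ to $(Z_{t+1},t+1)$.
\end{itemize}
The block is \emph{proper} if $Z_T\ge1$. It is then a triangulated disk, and identifying $(0,t)$ with $(Z_t,t)$ for all $t$ turns it into an annulus. The descendants of consecutive individuals in one generation form a sub-block.

The generic random tree \cite{trees} is the infinite tree whose first $k$ generations have the GW law, started from one individual, weighted by $Z_k$. Apply the construction above to its generations $1,2,\dots$, identify the two sides, and join a root $o$ to the vertices of generation $1$. The result is the \emph{generic causal triangulation} $G$, and $|S_k|=Z_k$. Up to orientation this is the bijection of \cite{DJW}, where it is shown that $f(x)=1/(2-x)$ gives the uniform infinite causal triangulation.

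The definition gives a Markov property. Given $G$ up to height $k$, with $Z_k=n$, the part between heights $k$ and $k+T$ is the annulus of a block $B(n,T)$ whose law is weighted by $Z_T/n$. Until Section \ref{sec:res} we only use unweighted blocks.

\begin{lemma}\label{lem:GW}
In $B(n,T)$ the variable $Z_T$ has mean $n$ and variance $\gamma nT$, and
$\E e^{\theta(Z_T-n)}\le e^{C\theta^2nT}$ for $|\theta|\le c/T$.
\end{lemma}
\begin{proof}
The mean and variance are standard. Near $0$ we have $\theta\le\log f(e^\theta)\le\theta+C_0\theta^2$. By induction on $t\le T$, the $t$-th iterate of this function lies in $[\theta,\theta+4C_0t\theta^2]$ when $|\theta|\le c/T$. Finally, $\log\E e^{\theta Z_T}$ is $n$ times the $T$-th iterate.
\end{proof}

By Doob's inequality we can therefore fix $K\ge2$ such that
\begin{equation}\label{K}
\PP\Big(\max_{t\le T}|Z_t-n|>n/20\Big)\le2T^{-40}\qquad\text{whenever } n\ge\tfrac12KT\log T .
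\end{equation}
A block is \emph{admissible} if $K/2\le n/(T\log T)\le2K$.

\subsection{The energy of a block}

If $B$ is a union of triangles and $u$ is a real or vector valued function on its vertices, put
\[
\En_B(u)=\frac12\sum_{\text{triangles of }B}\ \sum_{\text{edges $vw$ of the triangle}}|u(v)-u(w)|^2 .
\]
Extend functions linearly to each triangle. On an equilateral triangle $\int|\nabla u|^2=\En(u)/\sqrt3$. Hence real functions $u,u'$ satisfy
\begin{equation}\label{area}
\int_B|du\wedge du'|\le\sqrt{\En_B(u)\En_B(u')/3}\,.
\end{equation}

Give the vertices of a proper block the positions $\Pi(i,t)=(i/Z_t,\,t/T)\in[0,1]^2$. Let $\Phi_B:B\to[0,1]^2$ be the harmonic function equal to $\Pi$ on $\partial B$. Define the quadratic form
\[
A_B(p)=\En_B(p\cdot\Phi_B)=\min\{\En_B(u):u=p\cdot\Pi\text{ on }\partial B\},\qquad p\in\mathbb R^2 .
\]
For a function $u$ on the annulus, let $\bar u_t$ be its mean over the vertices at height $t$, and put
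\[
\Gamma_B=\max_{u\text{ non-constant}}\frac{(\bar u_T-\bar u_0)^2}{\En_B(u)} .
\]
Then
\begin{equation}\label{dual}
1/A_B(e_2)\le\Gamma_B\le A_B(e_1)/3 .
\end{equation}
For the first inequality take $u=\Phi_{B,2}$. For the second, Stokes' theorem gives $|\int d\Phi_{B,1}\wedge du|=|\bar u_T-\bar u_0|$, and \eqref{area} applies.

For improper blocks set $A_B=0$ and $\Gamma_B=0$. In all cases $\tr A_B\le C\sum_tZ_t$, so $\|\tr A_B\|_4\le T^3$ for large admissible blocks. We call an event \emph{negligible} if its probability is $O(T^{-30})$. The restriction of $\tr A_B$ to such an event has $L^2$ norm $O(T^{-4})$.

\subsection{Subdivisions}\label{sec:sub}

Given integers $N,M$, put $X=n/N$, $Y=T/M$ and $t_j=\lfloor jY\rfloor$. For $0\le j\le M$ choose integer \emph{cuts}
\[
0=x_j(0)\le x_j(1)\le\dots\le x_j(N)=Z_{t_j},
\]
depending only on the block up to height $t_j$. \emph{Equal cuts} are $x_j(i)=\lfloor iZ_{t_j}/N\rfloor$.

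A \emph{cell} is a pair $a=(i,j)$ with $1\le i\le N$ and $0\le j<M$. The individuals between $x_j(i-1)$ and $x_j(i)$ generate a sub-block $B_a$ ending at height $t_{j+1}$. Its top runs from $x'_j(i-1)$ to $x'_j(i)$, say. We write $A_a,\Phi_a$ for $A_{B_a},\Phi_{B_a}$, and $\avg$ for the average over cells. Order the cells by $j$ and then by $i$. Given the earlier sub-blocks, which we call the \emph{past}, $B_a$ has the law of a block of its width and height.

The subdivision is \emph{regular} if all spacings $x_j(i)-x_j(i-1)$ lie in $[2X/3,4X/3]$ and the top and bottom of each $B_a$ differ in length by at most $X/15$. In that case extend $x_j$ and $x_j'$ to $[0,N]$ by linear interpolation, and put $h_j=x_{j+1}^{-1}\circ x'_j$. This is a homeomorphism of $[0,N]$ with $h_j'\le3$. Define
\[
\hat\Pi(i,j)=\big(Nx_j(i)/Z_{t_j},\ Mt_j/T\big),\qquad 0\le i\le N,\quad 0\le j\le M .
\]

\begin{lemma}\label{lem:glue}
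Suppose the subdivision is regular. Let $g(i,j)$ be real numbers equal to $p\cdot\hat\Pi(i,j)$ on the boundary of the grid. Interpolate $g$ linearly in its first variable, and put
\[
F_a(y,\tau)=(1-\tau)g(y,j)+\tau g(h_j(y),j+1),\qquad (y,\tau)\in[i-1,i]\times[0,1].
\]
Then the formula $u=F_a(i-1+\Phi_{a,1},\Phi_{a,2})$ on $B_a$ defines a function on $B$ with boundary values $Np_1\Pi_1+Mp_2\Pi_2$. For every $P\in\mathbb R^2$,
\[
\sqrt{\En_{B_a}(u)}\le\sqrt{A_a(P)}+\sqrt{\tr A_a}\ \sup|\nabla F_a-P| .
\]
\end{lemma}
\begin{proof}
Neighbouring sub-blocks in one layer give the same values on their common side. The vertex $(x,t_j)$ receives the value $g(x_j^{-1}(x),j)$ both from above and from below. So $u$ is well defined and has the stated boundary values. On $B_a$, the difference $u-P\cdot\Phi_a$ is a function of $\Phi_a$ with Lipschitz constant $\sup|\nabla F_a-P|$. Since $\En_{B_a}(\Phi_a)=\tr A_a$, the triangle inequality completes the proof.
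\end{proof}

The choice $g=p\cdot\hat\Pi$ with $|p|\le1$ has $|\nabla F_a|\le CN$. So every regular subdivision satisfies
\begin{equation}\label{crude}
A_B(Np_1,Mp_2)\le CN^2\sum_a\tr A_a .
\end{equation}

Now fix $N$ and $M$, use equal cuts, and let $T\to\infty$. We call the subdivisions \emph{even} if every generation of every sub-block has size $(1+o(1))X$. For admissible blocks this holds in probability, by Doob's inequality. For even subdivisions the same choice of $g$ has $\nabla F_a\to p$ uniformly. We obtain a map $\Psi:B\to[0,1]^2$, equal to $\Pi$ on $\partial B$ and at the heights $t_j$, such that for $|p|\le1$
\begin{equation}\label{even}
\En_{B_a}(Np_1\Psi_1+Mp_2\Psi_2)\le A_a(p)+o(1)\tr A_a .
\end{equation}
Both $\Psi$ and $\Pi$ map $B_a$ into an $o(1)$-neighbourhood of $[\frac{i-1}N,\frac iN]\times[\frac jM,\frac{j+1}M]$.

\section{Renormalization of the block energy}\label{sec:ren}

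For $\ell>0$ let $q_\ell(p)=p_1^2/\ell+\ell p_2^2$. A homogeneous $n\times T$ rectangle with horizontal conductivity $\sigma D$ and vertical conductivity $\sigma/D$ has energy form $\sigma q_{n/(DT)}$. We say that $H(s,D,\sigma,z)$ holds if every admissible block with $e^s\le T\le2e^s$ satisfies
\[
A_B\le\sigma(1+\zeta)\,q_{n/(DT)}\qquad\text{for some }\zeta=\zeta(B)\ge0\text{ with }\|\zeta\|_2\le z .
\]

\begin{proposition}\label{prop:step}
Fix $\Lambda>1$. Let $s$ be sufficiently large, depending only on $\Lambda$ and $f$. Suppose that
\[
\Lambda^{-1}\le D/s\le\Lambda,\qquad\sigma\ge1,\qquad z\le1,\qquad s^{13/24}\le\Delta\le3s^{13/24}.
\]
Then $H(s,D,\sigma,z)$ implies
\[
H\Big(s+\Delta,\ D+\frac{\gamma\Delta}{2\pi},\ \sigma(1+2z+s^{-0.49}),\ (s+\Delta)^{-4}\Big).
\]
\end{proposition}

\begin{proof}
Constants in this proof may depend on $\Lambda$. Let $B$ be admissible with $e^{s+\Delta}\le T\le2e^{s+\Delta}$. Take $M=\lfloor T/(\frac32e^s)\rfloor$ and $N=\lfloor n/(KsY)\rfloor$. Then $M\asymp N\asymp e^\Delta$, and the hypothesis applies to every sub-block with width in $[2X/3,4X/3]$. Put $\zeta_a=\zeta(B_a)$ for such sub-blocks and $\zeta_a=0$ for the others, so that $\E(\zeta_a^2\mid\text{past})\le z^2$. Set
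\[
\eps=s^{-1/2},\quad\eta=s^{-1/6},\quad\lambda=s^{1/8},\quad
\ell=\frac X{DY},\quad v=\frac{\gamma Y}X,\quad\kappa=\frac{\gamma\Delta}{2\pi D}.
\]
Thus $\eta^3=\eps$, $\ell\asymp1$, $v\asymp\eps^2$, $\lambda\Delta\asymp\eta^2/\eps^2$ and $\kappa\to0$. The new value of $D$ is $(1+\kappa)D$. So it suffices to find $\zeta\ge0$ with $\|\zeta\|_2\le s^{-5}$ such that, for all unit vectors $p$,
\begin{equation}\label{goal}
\frac{A_B(Np_1,Mp_2)}{NM}\le\sigma(1+2z+s^{-0.49}+\zeta)\,q_{\ell/(1+\kappa)}(p).
\end{equation}

We will move the cuts so as to keep all sub-blocks of nearly equal width, and then correct the linear function for the distortion this causes. Below, $\xi$ will be the growth of a sub-block, $\mu$ its excess width and $J$ the displacement of a cut, all in units of $X$. The corrections are $\phi$ and $\psi$.

\medskip\noindent\emph{Step 1: linear forms.}
Let $\xi(i,j)$ be a real array indexed by the cells, extended by zero to other $j$. For $1\le k<N$ put
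\[
\cc_k(i)=\sqrt{\tfrac2N}\cos\frac{\pi k(i-\frac12)}N,\qquad
\sn_k(i)=\sqrt{\tfrac2N}\sin\frac{\pi ki}N,\qquad
\omega_k=2\sin\frac{\pi k}{2N}\asymp\frac kN .
\]
Each of the two families is orthonormal on $\{1,\dots,N\}$, and
\[
\sn_k(i)-\sn_k(i-1)=\omega_k\cc_k(i),\qquad \cc_k(i+1)-\cc_k(i)=-\omega_k\sn_k(i).
\]
Let $\hat\xi_k(j)=\sum_i\cc_k(i)\xi(i,j)$. Define $\varrho_k\in(0,1)$ by $\varrho_k+\varrho_k^{-1}=2+\omega_k^2/\ell^2$, and define kernels on $\mathbb Z$ by
\[
\Pk_k(d)=e^{-\lambda\omega_kd}\,1_{d\ge1},\qquad \Gk_k(d)=\frac{\varrho_k^{|d|}}{\varrho_k^{-1}-\varrho_k}.
\]
Then
\begin{equation}\label{green}
\Gk_k(d+1)-2\Gk_k(d)+\Gk_k(d-1)=\ell^{-2}\omega_k^2\Gk_k(d)-1_{d=0},
\end{equation}
and both $\omega_k\Gk_k(d)$ and $|\Gk_k(d+1)-\Gk_k(d)|$ are at most $Ce^{-c\omega_k|d|}$. With $*$ denoting convolution in $j$, define
\begin{align*}
\mu(i,j)&=\bar\mu(j)+\sum_k\cc_k(i)\,(\Pk_k*\hat\xi_k)(j),\qquad
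\bar\mu(j)=\frac1N\sum_{j'<j}\sum_{i'}\xi(i',j'),\\
J(i,j)&=\sum_k\sn_k(i)\,\frac{e^{\lambda\omega_k}-1}{\omega_k}\,(\Pk_k*\hat\xi_k)(j+1),\\
\psi(i,j)&=\sum_k\cc_k(i)\,(\Gk_k*\hat\xi_k)(j),\\
\phi(i,j)&=\sum_k\frac{\sn_k(i)}{\omega_k}\Big[(\Pk_k*\hat\xi_k)(j)+(\Gk_k*\hat\xi_k)(j)-(\Gk_k*\hat\xi_k)(j-1)\Big].
\end{align*}
Write $\partial_1g(i,j)=g(i,j)-g(i-1,j)$ and $\partial_2g(i,j)=g(i,j+1)-g(i,j)$. Checking each $k$ separately, and using \eqref{green} for the last identity, we find
\begin{equation}\label{ident}
\begin{aligned}
\partial_2\mu+\partial_1J&=\xi,\\
\partial_1\phi(i,j)&=\mu(i,j)-\bar\mu(j)+\partial_2\psi(i,j-1),\\
\partial_2\phi(i,j)&=-J(i,j)-\ell^{-2}\partial_1\psi(i+1,j).
\end{aligned}
\end{equation}

For a linear form $L=\sum_bL^b\xi_b$ let $[L]^2=\sum_b(L^b)^2$. A sum over $k$ of the type above, with kernels $\mathsf K_k$, has $[L]^2\le\frac2N\sum_k\sum_d\mathsf K_k(d)^2$. The inner sum is at most a constant times
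\begin{itemize}
\item $(\lambda\omega_k)^{-1}$ for $\mu$, and $\lambda/\omega_k$ for $J$;
\item $1/\omega_k$ for the first differences of $\psi$;
\item $1$ for $\partial_1\mu$, $\partial_1J$ and the second differences of $\psi$;
\item $\omega_k^{-3}$ for $\phi$, $\psi$ and the partial sums of $\mu$.
\end{itemize}
Summing over $k$, and using \eqref{ident} and $[\bar\mu]^2\le M/N$, gives
\begin{equation}\label{norms}
[L]\le\begin{cases}
C&\text{for }\bar\mu,\ \partial_1\mu,\ \partial_2\mu,\ \partial_1J,\ \partial_1^2\phi,\ \partial_1\partial_2\phi\text{ and second differences of }\psi,\\
C\sqrt{\Delta/\lambda}&\text{for }\mu,\\
C\eta/\eps&\text{for }\mu,\ J\text{ and first differences of }\phi,\psi,\\
CN&\text{for }\phi,\ \psi\text{ and }\sum_{i'\le i}\mu(i',j).
\end{cases}
\end{equation}
Each coefficient of $\mu(i,j)$ is at most $2$ in absolute value.

\medskip\noindent\emph{Step 2: the cuts.}
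We define the cuts and a random array $\xi$ layer by layer. This is possible because $\mu(\cdot,j)$ involves only layers below $j$. Let $j_*$ be the first $j\le M$ with $\max_i|\mu(i,j)|>1/4$, or $\infty$ if there is none. For $j<j_*$ put
\[
x_j(i)=\Big\lfloor X\sum_{i'\le i}\big(1+\mu(i',j)\big)\Big\rfloor,\qquad
\xi_a=\frac{\text{top length of }B_a-\text{width of }B_a}{X}.
\]
The definition of $\bar\mu$ ensures that $x_j(N)=Z_{t_j}$. For $j\ge j_*$ use equal cuts and put $\xi_a=0$.

By Lemma \ref{lem:GW} the $\xi_a$ are martingale differences, and
\begin{equation}\label{xi}
\begin{aligned}
\E(\xi_a^2\mid\text{past})&=v\big(1+\mu_a+O(e^{-s})\big)1_{j<j_*},\\
\E(e^{\theta\xi_a}\mid\text{past})&\le e^{C\theta^2/s}\qquad(|\theta|\le cs).
\end{aligned}
\end{equation}
The exponential Chebyshev inequality now gives, for any deterministic linear form,
\begin{equation}\label{tail}
\PP(|L|>x)\le2\exp\Big(-cs\min\Big\{\frac{x^2}{[L]^2},\frac x{\max_b|L^b|}\Big\}\Big).
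\end{equation}
The same holds conditionally on the past of a cell if $L$ involves no earlier cell. Since $s\lambda/\Delta\asymp s^{7/12}$, which is much larger than $\log N$, we get $\PP(j_*<\infty)\le\exp(-cs^{7/12})$.

Let $\mathcal R$ be the event that the subdivision is regular, that $J$ and the first differences of $\phi,\psi$ are bounded by $s$ on the grid, and that $\phi,\psi$ are bounded by $sN$ there. Its complement is negligible, by \eqref{K} applied to $B$ and to the sub-blocks, and by \eqref{tail}. Let $\mathcal M=\mathcal R\cap\{j_*=\infty\}$.

We write $O_*(y)$ for a random variable whose $L^\alpha$ norm is at most $C_\alpha y$ for every finite $\alpha$, uniformly in the cell. If the variable depends on $p$, the supremum over unit vectors is taken first. Burkholder's inequality states that martingale differences satisfy
\begin{equation}\label{burk}
\Big\|\sum_b d_b\Big\|_\alpha^2\le C_\alpha\sum_b\|d_b\|_\alpha^2\qquad(\alpha\ge2).
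\end{equation}
By \eqref{xi}, $\E(|\xi_a|^\alpha\mid\text{past})\le C_\alpha\eps^\alpha$. Hence $L=O_*(\eps[L])$ for every linear form.

\medskip\noindent\emph{Step 3: the trial function.}
In this step all estimates are on $\mathcal M$. Let
\[
\chi(i,j)=\min\Big\{1,\frac{\min(i,N-i,j,M-j)}{\eta^2N}\Big\},\qquad
\beta(i)=\hat\Pi_1(i,M)-i .
\]
Then $\beta(0)=\beta(N)=0$. Also $\beta=O_*(\eps N)$ and $\partial_1\beta=O_*(\eta)$, by \eqref{norms} and the formula for $x_M$. Apply Lemma \ref{lem:glue} with
\[
g(i,j)=p_1\Big(i+\chi\phi+(1-\chi)\frac jM\beta(i)\Big)+p_2\,(j+\chi\psi),
\]
altered by $O(e^{-s})$ on the boundary of the grid so that it equals $p\cdot\hat\Pi$ there.

For a cell $a=(i,j)$ write $m=1+\mu(i,j)\in[\frac34,\frac54]$ and $P_a=(\partial_1g,\ \partial_2g+J\partial_1g/m)$. The hypothesis reads $A_a\le\sigma(1+\zeta_a)q_{\ell_a}$, where $\ell_a=\ell m+O(e^{-s})$. Therefore
\begin{equation}\label{sum}
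\frac{A_B(Np_1,Mp_2)}{NM}\le\sigma\avg(1+\zeta_a)E_a,\qquad
E_a=\Big(\sqrt{q_{\ell_a}(P_a)}+C\sup|\nabla F_a-P_a|\Big)^2 .
\end{equation}

Summing the first identity of \eqref{ident} over $i$ gives $x_j'(i)-x_{j+1}(i)=XJ(i,j)+O(1)$. With $J$ interpolated linearly, this becomes
\begin{equation}\label{shift}
x_{j+1}(h_j(y))-x_{j+1}(y)=XJ(y,j)+O(1).
\end{equation}
In particular $|h_j(y)-y|\le Cs$. The first differences of $g$ are at most $Cs^2$. Hence $|\nabla F_a|\le Cs^3$ and $E_a\le Cs^6$ everywhere on $\mathcal M$.

Outside an event whose probability decays faster than any power of $s$, both $|J(i-1,j)|$ and $|J(i,j)|$ are at most $1/2$. By the polynomial bounds just obtained, that event can be ignored in the $O_*$ estimates for the cell $a$. Then $|h_j(y)-y|<1$ on $[i-1,i]$. By \eqref{norms}, the slopes of $x_{j+1}$ within distance $1$ of this interval, and the slope of $x'_j$ on it, all equal $X(m+O_*(\eps))$. So \eqref{shift} gives, uniformly on $[i-1,i]$,
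\[
h_j(y)=y+J(i,j)/m+O_*(\eps),\qquad h_j'(y)=1+O_*(\eps).
\]

Since $\eps N/(\eta^2N)=\eta$, the first differences of $g$ equal $p+O_*(\eta)$. Thus $E_a=q_\ell(p)+O_*(\eta)$ in every cell. Now call a cell \emph{interior} if $\chi=1$ at all grid points within distance $3$ of it. In an interior cell $\partial_1^2g$ and $\partial_1\partial_2g$ are $O_*(\eps)$. Hence $\nabla F_a=P_a+O_*(\eps)$ there, and
\[
E_a=\frac{(\partial_1g)^2}{\ell m}+\ell m\Big(\partial_2g+\frac Jm\partial_1g\Big)^2+O_*(\eps).
\]

Abbreviate $\phi_1=\partial_1\phi$ and so on. In an interior cell $\partial_1g=p_1(1+\phi_1)+p_2\psi_1$ and $\partial_2g=p_1\phi_2+p_2(1+\psi_2)$. Expand $E_a$ to second order; the cubic remainder is $O_*(\eta^3)=O_*(\eps)$. The coefficients of $p_1^2/\ell$, of $\ell p_2^2$ and of $2p_1p_2$ are respectively
\begin{gather*}
1+2\phi_1-\mu+(\phi_1-\mu)^2+\ell^2(\phi_2+J)^2,\\
1+\mu+2\psi_2+\psi_2^2+\ell^{-2}\psi_1^2+2\mu\psi_2+2J\psi_1,\\
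\ell^{-1}\psi_1(1+\phi_1-\mu)+\ell(\phi_2+J)(1+\psi_2)+\ell(\mu\phi_2+J\phi_1).
\end{gather*}
By \eqref{ident} and \eqref{norms}, $\phi_1-\mu=\psi_2+O_*(\eps)$ and $\phi_2+J=-\ell^{-2}\psi_1+O_*(\eps)$. With $I=\psi_2^2+\ell^{-2}\psi_1^2$ we conclude that
\begin{equation}\label{expand}
\begin{split}
E_a={}&\frac{p_1^2}\ell\,(1+\phi_1+\psi_2+I)
+\ell p_2^2\,\big(1+\phi_1+\psi_2-I+2(\phi_1\psi_2-\phi_2\psi_1)\big)\\
&+2\ell p_1p_2\,(\mu\phi_2+J\phi_1)+O_*(\eps).
\end{split}
\end{equation}
The opposite signs of $I$ are the reason that $D$ grows while $\sigma$ stays almost constant.

The other cells form a fraction $O(\eta^2)$ of all cells, and in them \eqref{expand} holds with error $O_*(\eta)$. So we may use \eqref{expand} in every cell when computing $\avg E_a$ up to $O_*(\eps)$.

\medskip\noindent\emph{Step 4: averaging.}
The sums of $\phi_1$ and $\psi_2$ telescope, so their averages are $O_*(\eps)$. Up to $O_*(\eps)$, the term $\phi_1\psi_2-\phi_2\psi_1$ is the integral over the cell of $d\phi\wedge d\psi$ for the bilinear interpolants. By Stokes' theorem these integrals add up to $\oint\phi\,d\psi=O_*(N^2\eps\eta)$. So this term also has average $O_*(\eps)$.

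Each remaining term is a multiple of $\avg L_aL'_a$, where $L$ is one of $\mu,\phi_1,\psi_1,\psi_2$ and $[L_a],[L'_a]\le C\eta/\eps$. Write it as $\sum Q_{bb'}\xi_b\xi_{b'}$ with $Q_{bb'}=\avg L_a^b(L_a')^{b'}$. The kernels of these four families $L$ have $\ell^1$ norm $O(N)$ on $|d|\le M$. By Parseval's identity and Young's inequality, the matrix $(L_a^b)$ has operator norm $O(N)$. Therefore
\[
\sum_{b,b'}Q_{bb'}^2\le C\eta^2/\eps^2,\qquad\sum_b|Q_{bb}|\le C\eta^2/\eps^2 .
\]
Applying \eqref{burk} twice shows that the off-diagonal part of the sum is $O_*(\eps\eta)$. Applying it once gives the same bound for $\sum Q_{bb}(\xi_b^2-\E(\xi_b^2\mid\text{past}))$. By \eqref{xi} and the bound on $\PP(j_*<\infty)$, we have $\E(\xi_b^2\mid\text{past})=v(1+O_*(\eta))$. Hence
\[
\avg L_aL_a'=v\tr Q+O_*(\eps).
\]

For $\mu\phi_2$ and $J\phi_1$, the trace has the form $\avg\sum_k\cc_k(i)\sn_k(i)w_k(j)$. The kernel bounds of Step 1 give $|w_k(j)|\le C\lambda/\omega_k$. Since $\sum_i\cc_k(i)\sn_k(i)=\omega_k/2$, the trace is $O(\lambda)$, and $v\lambda=O(\eps)$.

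For $I$ the trace is
\[
\frac1{NM}\sum_k\sum_{|d|<M}(M-|d|)\Big[\big(\Gk_k(d+1)-\Gk_k(d)\big)^2+\ell^{-2}\omega_k^2\Gk_k(d)^2\Big].
\]
The bracket is at most $Ce^{-c\omega_k|d|}$. By \eqref{green} its sum over $d\in\mathbb Z$ is $\Gk_k(0)=\ell N/(2\pi k)+O(1)$. Replacing $(M-|d|)_+$ by $M$ costs $O(N^{-2}\sum_k\omega_k^{-2})=O(1)$. So the trace is $\ell\Delta/(2\pi)+O(1)$. As $v\ell=\gamma/D$, it follows that $\avg I=\kappa+O_*(\eps)$. Thus, on $\mathcal M$,
\begin{equation}\label{mean}
\avg E_a=(1+\kappa)\frac{p_1^2}\ell+(1-\kappa)\ell p_2^2+O_*(\eps)\le q_{\ell/(1+\kappa)}(p)+O_*(\eps).
\end{equation}
The amount by which the last term exceeds $s^{-0.49}q_{\ell/(1+\kappa)}(p)$ has $L^2$ norm $O(s^{-10})$.

\medskip\noindent\emph{Step 5: the remaining errors.}
Let $\iota_a$ be the indicator of the event that $\mathcal M$ holds and $E_a>2q_{\ell/(1+\kappa)}(p)$ for some unit $p$. By Step 3, $\|\iota_a\|_2=O(s^{-40})$. On $\mathcal M$,
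\[
\avg\zeta_aE_a\le2q_{\ell/(1+\kappa)}(p)\avg\zeta_a+Cs^{26}\avg\iota_a+Cs^6\avg\zeta_a1_{\zeta_a>s^{20}} .
\]
The conditional means of $\zeta_a$ and of $\zeta_a1_{\zeta_a>s^{20}}$ are at most $z$ and $s^{-20}$ respectively. The martingale parts of their averages have $L^2$ norm at most $(NM)^{-1/2}$. Together with \eqref{sum} and \eqref{mean}, this proves \eqref{goal} on $\mathcal M$ with $\|\zeta\|_2=O(s^{-10})$.

Next consider $\mathcal R\setminus\mathcal M$, and fix a cell $a$. On this event $|\mu(i,j)|>1/4$ for some $(i,j)$, and the cell $a$ contributes at most $2/15$ to that linear form. So either the cells before $a$ or the cells after $a$ contribute more than $1/20$. The first alternative is determined by the past of $a$. The second is bounded by \eqref{tail} conditionally on that past and on $B_a$. Summing over $(i,j)$ gives
\[
\E\big[(1+\zeta_a)^21_{\mathcal R\setminus\mathcal M}\big]\le\exp(-cs^{7/12}).
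\]
By \eqref{crude} we may take $\zeta=CN^2\avg(1+\zeta_a)$ on $\mathcal R\setminus\mathcal M$, and this contributes $O(s^{-10})$ to $\|\zeta\|_2$. Finally, on the negligible event $\mathcal R^c$ take $\zeta=C\tr A_B$. This proves \eqref{goal}.
\end{proof}

Call $\sigma$ \emph{attainable} if all admissible blocks of sufficiently large height satisfy
\begin{equation}\label{attain}
A_B\le\sigma(1+\zeta)\,q_{\ell(B)},\qquad \ell(B)=\frac{2\pi n}{\gamma T\log T},\qquad\|\zeta\|_2\le(\log T)^{-4}.
\end{equation}

\begin{corollary}\label{cor}
Fix $\Lambda>1$ and $\delta>0$, and let $s$ be large depending on them. If $H(s,D,\sigma,z)$ holds with $\Lambda^{-1}\le D/s\le\Lambda$, $\sigma\ge1$ and $z\le1$, then $\sigma(1+2z)(1+\delta)$ is attainable. The infimum $\sigma_*$ of the attainable numbers satisfies $\sqrt3\le\sigma_*<\infty$.
\end{corollary}
\begin{proof}
Enlarge $\Lambda$ so that $\gamma/2\pi\in[\Lambda^{-1},\Lambda]$. The condition on $D/s$ is then preserved by Proposition \ref{prop:step}. Iterate that proposition along $s_0=s$, $s_{k+1}=s_k+s_k^{13/24}$. Any $s'\in[s_{k+1},s_{k+2}]$ can be reached from $s_k$ in one step. Since $0.49+13/24>1$, the sum $\sum_ks_k^{-0.49}$ is finite and tends to $0$ as $s\to\infty$. So for all $s'\ge s_1$ we obtain
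\[
H\big(s',\ D+\gamma(s'-s)/2\pi,\ \sigma(1+2z)(1+\delta/2),\ (s')^{-4}\big).
\]
Taking $s'=\log T\to\infty$ proves the first statement.

For fixed $s$ there are finitely many admissible pairs $(n,T)$ with $e^s\le T\le2e^s$. So $H(s,s,\sigma,1)$ holds for some finite $\sigma$, and $\sigma_*<\infty$. By \eqref{dual}, proper blocks satisfy $A_B(e_1)A_B(e_2)\ge3$. Hence $\sigma_*\ge\sqrt3$.
\end{proof}

\section{The effective conductivity}\label{sec:cond}

Call a sequence of blocks \emph{standard} if $T\to\infty$ and $n/(T\log T)\to K$. Along such a sequence $\ell(B)$ tends to $\ell_0=2\pi K/\gamma$.

\begin{proposition}\label{prop:limit}
Along every standard sequence, $A_B\to\sigma_*q_{\ell_0}$ and $\Gamma_B\to1/(\sigma_*\ell_0)$ in probability.
\end{proposition}

For the proof we need to know that the energy is insensitive to small changes at the boundary. If $B'$ is a union of triangles of $B$, let $\partial B'$ be the set of its vertices that lie on $\partial B$ or on a triangle outside $B'$.

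\begin{lemma}\label{lem:bdry}
Fix $\theta\in(0,\frac1{10})$, and let $T\to\infty$ with $2K/3\le n/(T\log T)\le3K/2$. With probability tending to $1$, the following holds for all $B'$, all $u:B'\to\mathbb R$ and all $|p|\le1$. Suppose that $\Pi$ maps the vertices of the triangles outside $B'$ to within $\theta$ of $\partial[0,1]^2$, and that $|u-p\cdot\Pi|\le\theta$ on $\partial B'$. Then
\[
\sqrt{A_B(p)}\le\sqrt{\En_{B'}(u)}+C\sqrt\theta,
\]
where $C$ does not depend on $\theta$.
\end{lemma}
\begin{proof}
Take the map $\Psi$ of Section \ref{sec:sub} with $N=M=\lceil1/\theta\rceil$. By \eqref{even} and \eqref{attain}, with probability tending to $1$ we have $|\Psi-\Pi|\le2\theta$ and $\En_{B_a}(\Psi)\le C/N^2$ for all $a$.

Let $\chi_0:[0,1]^2\to[0,1]$ be $\theta^{-1}$-Lipschitz, equal to $0$ within $3\theta$ of the boundary and equal to $1$ beyond $4\theta$. Put $\chi=\chi_0\circ\Psi$. It vanishes on $\partial B'$ and outside $B'$. Let $B''$ be the union of the $O(N)$ sub-blocks on which $\chi\not\equiv1$. Then $\En_{B''}(\Psi)\le C\theta$ and $\En_B(\chi)\le C/\theta$.

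Let $d$ be $u-p\cdot\Psi$ truncated to $[-3\theta,3\theta]$. The function $u'=u-(1-\chi)d$ equals $p\cdot\Psi$ on $\partial B'$. Extend it by $p\cdot\Psi$ to the rest of $B$. Along an edge, the increment of $d$ is that of $u-p\cdot\Psi$ times a number in $[0,1]$. So on the edges of each triangle
\[
|\nabla u'|\le1_{B'}|\nabla u|+1_{B''}|\nabla\Psi|+3\theta|\nabla\chi| .
\]
Since $u'=p\cdot\Pi$ on $\partial B$, the lemma follows from the triangle inequality.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:limit}: convergence of $A_B$]
By \eqref{attain}, the positive part of $A_B-\sigma_*q_{\ell_0}$ tends to $0$ in $L^2$. So it suffices to show that $\E A_B\to\sigma_*q_{\ell_0}$.

Suppose not. Then along a subsequence $\E A_B\to\bar A$, where $\sigma_*q_{\ell_0}-\bar A$ is non-negative and non-zero. This difference has a positive diagonal entry. Hence the diagonal part of $\bar A$ is $\sigma'q_{\ell'}$ for some $\ell'$ and some $\sigma'<\sigma_*$. By \eqref{dual} and the Cauchy--Schwarz inequality, $\sigma'\ge\sqrt3$. We will deduce that a number smaller than $\sigma_*$ is attainable.

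Let $(n,T)$ run along this subsequence and fix a small $\theta$. Consider a block $\tilde B$ whose width and height are $n$ and $T$ multiplied by factors in $[1+\theta,1+2\theta]$. We claim that, for large $T$ and uniformly in these factors,
\begin{equation}\label{diag}
\E A_{\tilde B}\le(1+C\sqrt\theta)\,\sigma'q_{\ell'} .
\end{equation}

Regard $\tilde B$ as part of a forest with infinitely many ancestors. The first $n$ ancestors generate a copy $B'$ of $B(n,T)$. Next, start at $(0,0)$ and at $(n,0)$ and always follow the rightmost upward edge, for $T$ steps. Read from right to left, the region $B^\dagger$ between these two paths is also a copy of $B(n,T)$. The horizontal coordinate of the first path is a critical GW process with one immigrant per generation, so its maximum is $O(T)=o(n)$ in probability.

Thus, with probability tending to $1$, both copies lie in $\tilde B$, and Lemma \ref{lem:bdry} applies to both with $\theta$ replaced by $C\theta$. On $B'$ use the function $p\cdot\Phi_{B'}$. On $B^\dagger$ use $p_1(1-\Phi_{B^\dagger,1})+p_2\Phi_{B^\dagger,2}$, whose energy is $A_{B^\dagger}(-p_1,p_2)$. Averaging the two bounds cancels the off-diagonal term in expectation. All the forms are bounded in $L^2$, so \eqref{diag} follows.

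Now fix $L\ge100/\theta$ and put $s=\log(LT)$. Let $B_1$ be any admissible block, of width $n_1$ and height $T_1\in[e^s,2e^s]$. Subdivide it by equal cuts with
\[
N=\Big\lfloor\frac{n_1}{(1+\frac32\theta)n}\Big\rfloor,\qquad
M=\Big\lfloor\frac{T_1}{(1+\frac32\theta)T}\Big\rfloor .
\]
Both numbers are of order $L$. With probability tending to $1$, every sub-block has the dimensions allowed in \eqref{diag}, and \eqref{even} holds. Count $A_a$ as zero if its dimensions are not allowed. Then the conditional mean of each $A_a$ obeys \eqref{diag}, and the martingale part of $\avg A_a$ has $L^2$ norm at most $C/L$.

The exceptional event has probability $o(1)$ and contributes $o(1)$ in $L^2$. Indeed, when the subdivision is regular this follows from \eqref{crude} and \eqref{attain}, and irregularity is negligible by \eqref{K}. We have shown that, for large $T$ in the subsequence,
\[
H\big(s,\ n/(\ell'T),\ \sigma'(1+C\sqrt\theta),\ C/L\big)
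\]
holds. Here $n/(\ell'Ts)\to K/\ell'$. For $\theta$ small and $L$ large, Corollary \ref{cor} gives an attainable number below $\sigma_*$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:limit}: convergence of $\Gamma_B$]
The lower bound follows from \eqref{dual} and the first part. For the upper bound, take the blocks of the sequence to be independent. Every subsequence has a further subsequence along which, almost surely, the following hold for each $N=2,4,8,\dots$:
\begin{itemize}
\item the $N\times N$ subdivisions are even;
\item $A_a\to\sigma_*q_{\ell_0}$ for every cell;
\item for each rational $\theta$, every sub-block eventually has the property in Lemma \ref{lem:bdry}.
\end{itemize}
Fix such a realization. It suffices to prove that $\limsup\Gamma_B\le1/(\sigma_*\ell_0)$, and for this we may pass to further subsequences.

Let $u$ be a maximizer for $\Gamma_B$ with $\En_B(u)=1$. It is harmonic away from the two boundary cycles. Regard $\Pi$ and $\Psi$ as maps to the cylinder $(\mathbb R/\mathbb Z)\times[0,1]$. Normalize $u$ to vanish at a vertex whose position tends to $(\frac12,\frac12)$. Place the energy of each triangle at the position of one of its vertices. We may assume that these probability measures converge weakly to a measure $\nu$.

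We first claim that for every interior point $x$ and all small $\rho$,
\begin{equation}\label{osc}
\limsup\big(\osc\{u(v):|\Pi(v)-x|\le\rho\}\big)^2\le C\,\nu\{y:\rho\le|y-x|\le4\rho\}.
\end{equation}
Take $N\ge100/\rho$. Let $\chi_0$ be $\rho^{-1}$-Lipschitz, equal to $1$ within $2\rho$ of $x$ and equal to $0$ beyond $3\rho$. By \eqref{even}, the function $\chi=\chi_0\circ\Psi$ eventually has $\En_B(\chi)\le C$. It equals $1$ on a connected union of sub-blocks containing the vertices in \eqref{osc}. It equals $0$ on a connected union of sub-blocks containing both boundary cycles.

Let $v,v'$ be two of the vertices in \eqref{osc}, with $u(v)>u(v')$. By the maximum principle there is a path from $v$ to the boundary on which $u\ge u(v)$, and a path from $v'$ to the boundary on which $u\le u(v')$. For all but finitely many $\tau\in(0,1)$, the set $\{\chi=\tau\}$ is a disjoint union of simple closed curves. By planarity, one of them separates the two connected sets just described, so it meets both paths. On that curve $u$ takes every value between $u(v')$ and $u(v)$. Hence $\int|du\wedge d\chi|\ge u(v)-u(v')$. Applying \eqref{area} to the triangles on which $\chi$ is not constant proves \eqref{osc}.

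The right side of \eqref{osc} tends to $0$ with $\rho$. By the Arzel\`a--Ascoli argument we may assume that $u-U\circ\Pi\to0$ uniformly over compact subsets of the open cylinder, for a continuous function $U$. For nearby points,
\[
|U(x)-U(y)|^2\le C\,\nu\{y':|y'-x|\le8|x-y|\}.
\]
Integrating over $x$ shows that the difference quotients of $U$ are locally bounded in $L^2$, so $U\in H^1_{\rm loc}$. At almost every $x$ the measure $\nu$ has a finite density $\nu'(x)$, and there $\limsup_{y\to x}|U(y)-U(x)|/|y-x|<\infty$. Stepanov's theorem \cite[3.1.9]{Federer} states that a function is differentiable at almost every point with this last property.

Let $x$ be such a point of differentiability, and put $p=\nabla U(x)$. Let $\square$ be a closed square of the $N\times N$ grid containing $x$, and let $B_a$ be the corresponding sub-block. Up to a translation, the position map $\Pi_a$ of $B_a$ is $N\Pi+o(1)$. So, up to an additive constant, $Nu$ is eventually within $\theta_N$ of $p\cdot\Pi_a$ on $B_a$, where $\theta_N\to0$ as $N\to\infty$. Apply Lemma \ref{lem:bdry} to $B_a$, after dividing by $\max(1,|p|)$. This gives
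\[
N^2\nu(\square)\ge\limsup N^2\En_{B_a}(u)\ge\sigma_*q_{\ell_0}(p)-o_N(1).
\]
Letting $N\to\infty$, we get $\nu'\ge\sigma_*\ell_0(\partial U/\partial x_2)^2$ almost everywhere. Since $\int\nu'\le1$, the means of $U$ over any two horizontal circles differ by at most $(\sigma_*\ell_0)^{-1/2}$. Consequently, for each $N$,
\[
\limsup|\bar u_{t_{N-1}}-\bar u_{t_1}|\le(\sigma_*\ell_0)^{-1/2}.
\]

The bottom and top layers of the subdivision are themselves blocks, and $\Psi_1$ has energy at most $C/N$ on each. By \eqref{dual}, the mean of $u$ changes by at most $C/\sqrt N$ across each of them. Letting $N\to\infty$ completes the proof.
\end{proof}

\section{Resistance of the infinite causal triangulation}\label{sec:res}

From now on $Z_k=|S_k|$ refers to the infinite triangulation $G$. By the Markov property, $\E(Z_{k+1}\mid Z_k)=Z_k+\gamma$, and $1/Z_k$ is a supermartingale. The mean of $1/Z_k$ is the probability that the unweighted process survives for $k$ generations, which is at most $C/k$ by Kolmogorov's estimate \cite{LP}. In particular $Z_k\to\infty$ almost surely.

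Let $T(1)=1$ and $T(n)=\max\{1,\lfloor n/(K\log n)\rfloor\}$ for $n\ge2$. The blocks $B(n,T(n))$ form a standard sequence. Define
\[
r_0=1,\qquad n_j=Z_{r_j},\qquad r_{j+1}=r_j+T(n_j).
\]
The $j$-th \emph{layer} of $G$ is the block between heights $r_j$ and $r_{j+1}$, and we write $A_j,\Gamma_j$ for its invariants. Let $R(a,b)$ be the effective resistance between $S_a$ and $S_b$. Then
\begin{equation}\label{series}
\sum_{k=i}^{j-1}\frac1{A_k(e_2)}\le R(r_i,r_j)\le\sum_{k=i}^{j-1}\Gamma_k,\qquad
R(1,r_j)\le R_G(r_j)\le1+\sum_{k<j}\Gamma_k .
\end{equation}
For the lower bound, apply Dirichlet's principle to a function that is affine in $\Phi_2$ on each layer, with increments proportional to $1/A_k(e_2)$. For the upper bounds, write the potential difference as a sum of differences of means over the cycles $S_{r_k}$, and use the Cauchy--Schwarz inequality. The edges at the root account for the term $1$.

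\begin{lemma}\label{lem:layers}
Almost surely:
\begin{enumerate}
\item[(i)] $(\log r_j)^2\sim(\log n_j)^2\sim\gamma j/K$;
\item[(ii)] $c\le1/A_j(e_2)\le\Gamma_j\le C$ for all but finitely many $j$;
\item[(iii)] $\sum_{k<j}1/A_k(e_2)\sim\sum_{k<j}\Gamma_k\sim j/(\sigma_*\ell_0)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Given $n_j=n$, write $n_{j+1}=n(1+x)$. Under the unweighted law, $x$ has mean $0$ and variance $\gamma T(n)/n$. By Lemma \ref{lem:GW}, its third absolute moment is $O((T(n)/n)^{3/2})$. The true law has density $1+x$. For all $x\ge-1$,
\[
(1+x)\log(1+x)=x+\tfrac12x^2+O(|x|^3),\qquad (1+x)\log^k(1+x)\le Cx^2\quad(k=2,4).
\]
The increment of $(\log n_j)^2$ is $2\log n\,\log(1+x)+\log^2(1+x)$. So its conditional mean is bounded and tends to $\gamma/K$ as $n\to\infty$. Its conditional second moment is at most $C(1+\log n)$.

It follows that $\E(\log n_j)^2\le C(j+1)$, and hence that the $j$-th increment has second moment $O(\sqrt{j+1})$. As $n_j\to\infty$, the strong law for martingales gives $(\log n_j)^2\sim\gamma j/K$. The statement for $r_j$ follows from $T(n_{j-1})\le r_j\le1+j\max_{i<j}n_i$.

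(ii) The weight $Z_T/n$ is bounded in $L^2$. By \eqref{attain} and the Cauchy--Schwarz inequality, the conditional probability that $\zeta>1$ in layer $j$ is $O((\log n_j)^{-4})$. This is summable by (i). Now use the conditional Borel--Cantelli lemma and \eqref{dual}.

(iii) Fix $\delta>0$. By Proposition \ref{prop:limit} and the bound on the weight, the conditional probability that $\Gamma_j$ or $1/A_j(e_2)$ differs from $1/(\sigma_*\ell_0)$ by more than $\delta$ tends to $0$. By the strong law for bounded martingale differences, the set of such $j$ has density zero. Together with (ii) this proves (iii).
\end{proof}

\begin{theorem}\label{thm:R}
For every generic causal triangulation, and in particular for the uniform infinite causal triangulation, almost surely
\[
\lim_{r\to\infty}\frac{R_G(r)}{(\log r)^2}=\frac1{2\pi\sigma_*},
\]
where $\sigma_*\in[\sqrt3,\infty)$ depends only on the offspring distribution.
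\end{theorem}
\begin{proof}
By \eqref{series} and Lemma \ref{lem:layers},
\[
R_G(r_j)\sim\frac j{\sigma_*\ell_0}\sim\frac{K(\log r_j)^2}{\gamma\sigma_*\ell_0}=\frac{(\log r_j)^2}{2\pi\sigma_*}.
\]
Since $R_G$ is increasing and $\log r_{j+1}\sim\log r_j$, the same holds along all $r$.
\end{proof}

\section{Return probabilities}\label{sec:walk}

Let $W_t$ be simple random walk on $G$ started at $o$, with law $\mathbf P$ and expectation $\mathbf E$. Write $|v|$ for the height of a vertex, and put
\[
V(r)=\sum_{|v|\le r}\deg v\le C\sum_{k\le r+1}Z_k .
\]
Since $\E V(r)\le Cr^2$, the Borel--Cantelli lemma along powers of $2$ gives $V(r)\le r^{2+o(1)}$ almost surely.

\begin{theorem}\label{thm:Q}
For every generic causal triangulation, almost surely, as $t\to\infty$ and $x\to0$,
\[
\sum_{k<t}p_G(k)\sim\deg(o)\,\frac{(\log t)^2}{8\pi\sigma_*},\qquad
Q_G(x)\sim\deg(o)\,\frac{(\log x)^2}{8\pi\sigma_*}.
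\]
\end{theorem}
\begin{proof}
Let $\tau_r$ be the hitting time of $S_r$. We use three standard facts \cite{LP}:
\begin{itemize}
\item the mean number of visits to $o$ before $\tau_r$ is $\deg(o)R_G(r)$;
\item $\mathbf E\tau_r\le V(r)R_G(r)$;
\item the Carne--Varopoulos bound $\mathbf P(W_k=v)\le2\sqrt{\deg v/\deg o}\;e^{-|v|^2/2k}$.
\end{itemize}
With the Markov property of the walk, they give
\[
\deg(o)R_G(r)\Big(1-\frac{V(r)R_G(r)}t\Big)\le\sum_{k<t}p_G(k)\le\deg(o)R_G(r)+2t^2V(r)e^{-r^2/2t}.
\]
Take $r=\lfloor t^{1/2-\delta}\rfloor$ on the left and $r=\lceil t^{1/2+\delta}\rceil$ on the right. Apply Theorem \ref{thm:R} and let $\delta\to0$. This proves the first statement, and the second follows by summation by parts.
\end{proof}

Theorem \ref{thm:Q} alone does not determine the order of the individual terms. For that we use the layers again.

\begin{theorem}\label{thm:p}
For every generic causal triangulation and every $\delta>0$ there is a constant $C$ with the following property. For each sufficiently large $t$, with probability at least $1-\delta$ the graph $G$ satisfies
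\[
\frac{\log t}{Ct}\le p_G(2t)\le\frac{C\log t}t,\qquad
\mathbf P\Big(\frac1C\sqrt{\frac t{\log t}}\le|W_t|\le C\sqrt{\frac t{\log t}}\Big)\ge1-\delta .
\]
\end{theorem}
\begin{proof}
Constants may now depend on $\delta$, and heights are rounded up to integers where necessary. Put
\[
L=\log t,\qquad r=\sqrt{t/L},\qquad w(a)=\max(a/r,\,r/a)^{1/10},\qquad
g(v)=\sum_{k<t}\frac{\mathbf P(W_k=v)}{\deg v}.
\]
Apply the maximal inequalities for $Z_k$ and $1/Z_k$ on each dyadic range of $k$, and sum over the ranges. With probability at least $1-\delta/2$,
\begin{equation}\label{profile}
ck/w(k)\le Z_k\le Ckw(k)\qquad\text{for all }k\ge1 .
\end{equation}
For large $t$, at the cost of another $\delta/2$, we may also assume that $\deg(o)\le C$, that $g(o)\le CL^2$, and that Lemma \ref{lem:layers}(ii) holds for all layers reaching above height $r/L^2$. The rest of the proof is deterministic.

Counting layers by means of \eqref{profile}, and using \eqref{series}, we get
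\begin{equation}\label{Rann}
R(a,2r)\le Cw(a)L\quad(r/L^2\le a\le r),\qquad R(\Lambda r,2\Lambda r)\ge c\Lambda^{-1/10}L .
\end{equation}
The second bound holds for each fixed $\Lambda\ge4$ once $t$ is large, with $c$ independent of $\Lambda$.

Let $\En$ be the Dirichlet form of $G$. We have $\sum_v g(v)\deg v=t$, and $\En(g,u)=u(o)-\mathbf Eu(W_t)$ for every function $u$. If $u$ is $g$ truncated to an interval $[\alpha,\beta]$, it follows that
\begin{equation}\label{trunc}
\En(u)\le\En(g,u)\le\beta-\alpha .
\end{equation}
Let $m(a)=\max_{|v|\ge a}g(v)$. The function $g$ has finite support and is subharmonic away from $o$. So $m(k)$ is attained on $S_k$, and $m(k)\le g(o)\le CL^2$. By \eqref{trunc}, the energy of $g$ at heights $a$ and above is at most $m(a)$.

Let $a\ge r/L^2$. Some $k\in[a,2a]$ has the two properties that the cycle $S_k$ carries energy at most $Cm(a)/a$ and that $\sum_{S_k}g\le Ct/a$. By \eqref{profile} and the Cauchy--Schwarz inequality on that cycle,
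\begin{equation}\label{level}
\osc_{S_k}g\le C\sqrt{w(a)m(a)},\qquad
m(2a)\le CLw(a)\frac{r^2}{a^2}+C\sqrt{w(a)m(a)}.
\end{equation}
In particular $m(2r)\le CL$.

Now suppose also that $a\le r/2$. Put $\alpha=m(2r)$ and $\beta=\min_{S_k}g$. If $\beta>\alpha$, truncate $g$ to $[\alpha,\beta]$ and set it equal to $\beta$ inside $S_k$. Dirichlet's principle and \eqref{trunc} then give $\beta-\alpha\le R(k,2r)$. In either case, \eqref{Rann} and \eqref{level} yield
\[
m(2a)\le\beta+\osc_{S_k}g\le Cw(a)L .
\]
Thus $g(v)\le Cw(|v|)L$ for $2r/L^2\le|v|\le2r$. Splitting the vertices into three ranges of height, we obtain
\[
\sum_vg(v)^2\deg v\le CL^4V(2r/L^2)+CL^2\sum_{1\le k\le2r}kw(k)^3+CLt\le CLt .
\]
By reversibility, the left side equals $\sum_{k,k'<t}p_G(k+k')/\deg(o)$. At least half of the pairs have even sum, and $p_G(2k)$ decreases in $k$. Hence $p_G(2t)\le CL/t$.

For fixed $\theta\in(0,1)$, the Cauchy--Schwarz inequality now gives
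\[
\mathbf P(|W_t|\le\theta r)^2\le p_G(2t)V(\theta r)\le C\theta^{19/10}.
\]
This is the lower bound on the displacement.

For the upper bound fix $\Lambda\ge4$. For large $t$, \eqref{level} with $a=\Lambda r/2$ gives $m(\Lambda r)\le CL\Lambda^{-19/10}$. Let $u$ equal $0$ up to height $\Lambda r$, equal $1$ from height $2\Lambda r$ on, and be harmonic in between. By \eqref{Rann},
\[
\mathbf P(|W_t|\ge2\Lambda r)\le\mathbf Eu(W_t)=-\En(g,u)\le\sqrt{\frac{m(\Lambda r)}{R(\Lambda r,2\Lambda r)}}\le C\Lambda^{-9/10}.
\]
This is at most $\min(\delta,1)/2$ when $\Lambda$ is large. Finally, for such $\Lambda$,
\[
p_G(2t)\ge\frac{\mathbf P(|W_t|\le2\Lambda r)^2}{V(2\Lambda r)}\ge\frac{cL}t .\qedhere
\]
\end{proof}

\section{Conclusions}

Generic causal triangulations have spectral dimension $2$, but they differ from a flat lattice by one power of a logarithm in the resistance, the return probability and the squared displacement. The reduced model of \cite{DJW} misses this effect: its resistance and its generating function are too small by a logarithmic factor. The powers of the logarithm are the same for all generic offspring distributions.

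Two questions remain open. First, we have not computed $\sigma_*$, even for the uniform ensemble. We only know that it is finite and at least $\sqrt3$, the conductivity of the regular triangular lattice. Second, genericity is used in Lemma \ref{lem:GW} to make degenerate blocks negligible, whereas the bounds of \cite{CHN} need only finite variance. We expect Theorem \ref{thm:R} to hold in that generality, but our proof does not cover it.

\end{document}
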